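\documentclass[oneside,a4paper,12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\Sl}{Sl}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\F}{\mathbb F}
\newcommand{\Hs}{\mathcal H}

\begin{document}

\title{Orbit Sums and the Conjectures of Lewis, Reiner and Stanton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a parabolic subgroup $P$ of $\Gl_n(\F_q)$ act on the polynomial ring $S=\F_q[x_1,\ldots,x_n]$ and on its quotient $Q$ by the $q^m$th powers of the variables. We decompose the cofixed spaces of $S$ and $Q$ explicitly, with one piece for each type of orbit. This proves the conjectures of Lewis, Reiner and Stanton for all $n$, $m$, $q$ and $P$, and gives a basis for the invariants of $Q$. It also determines how often each indecomposable summand of the permutation module on complete flags occurs as a summand in each degree of $S$.
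\end{abstract}

\maketitle

\section{Introduction}

Let $k=\F_q$ and let $G=\Gl_n(k)$ act on $S=k[x_1,\ldots,x_n]$ by linear substitutions. It also acts on the finite dimensional ring
\[
Q=S/(x_1^{q^m},\ldots,x_n^{q^m}).
\]
We study the invariants $Q^G$ and the cofixed space $S_G$, which is the largest quotient of $S$ with trivial action. We do the same for every parabolic subgroup of $G$.

Only finitely many isomorphism types of indecomposable $kG$-summands occur in $S$ \cite{KS}. Symonds \cite{Sy} showed that the modules obtained by applying a functor to $S$, among them a module $\Hom^{\oplus}_{kG}(M,S)$ that counts the summands isomorphic to $M$, have dimension and depth bounded in terms of fixed point sets. One would like to have the modules themselves, or at least their Hilbert series $\Hs(-,t)$. For the cofixed space, Lewis, Reiner and Stanton \cite{LRS} conjectured an exact formula, together with a finer one for $Q^G$ that is an analogue for $\Gl_n(\F_q)$ of the Catalan numbers of a reflection group. We prove both.

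\begin{theorem}(cf.\ Corollary~\ref{c:hilb})
For all $n$, $m$ and $q$ we have
\[
\Hs(Q^G,t)=\sum_{b=0}^{\min(n,m)} t^{(n-b)(q^m-q^b)}\prod_{j=0}^{b-1}\frac{1-t^{q^m-q^j}}{1-t^{q^b-q^j}}
\]
and
\[
\Hs(S_G,t)=\sum_{b=0}^{n} t^{n(q^b-1)}\prod_{j=0}^{b-1}\frac{1}{1-t^{q^b-q^j}}.
\]
The formulas conjectured in \cite{LRS} for the parabolic subgroups of $G$ also hold.
\end{theorem}

Some small cases are verified in \cite{LRS}. Goyal \cite{Goyal} constructed families of invariants, and Drescher and Shepler \cite{DS} treated the analogous problem for groups that fix a hyperplane. Ha, Hai and Nghia proved the conjectures for the Borel subgroup \cite{HHN1} and for all parabolic subgroups when $n\leq 3$ \cite{HHN2}, and a preprint of Phuc \cite{Phuc} addresses $n=4$. There is a recent account in \cite{Hoang}. As far as we know, the conjectures were open for $G$ itself in general rank. Our proof does not use any of these cases.

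The formulas come from explicit isomorphisms. Let $D_b$ be the Dickson algebra in $b$ variables and let $f\in D_b[y]$ be the monic polynomial whose roots are the linear forms in those variables. Let $R_b$ be the largest quotient of $D_b$ over which $f$ divides $y^{q^m}$.

\begin{theorem}(cf.\ Theorem~\ref{t:main} and Proposition~\ref{p:basis})
Summing a polynomial over all $n$-tuples of roots of $f$, and removing a common factor, gives isomorphisms
\[
S_G\cong\bigoplus_{b=0}^n D_b,\qquad Q_G\cong\bigoplus_{b=0}^n R_b,
\]
where the $b$th summand is shifted up in degree by $n(q^b-1)$. The coefficients of the elements $\prod_j \bigl(x_j^{q^m}/f(x_j)\bigr)\in R_b\otimes Q$ with respect to bases of the $R_b$ form a basis of $Q^G$.
\end{theorem}

This has a consequence for the decomposition of $S$. The permutation module on complete flags has one indecomposable summand $Y_\alpha$ for each composition $\alpha$ of $n$. The trivial module and the Steinberg module are the two extreme cases.

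\begin{theorem}(cf.\ Theorem~\ref{t:sum})
The module $Y_\alpha$ is a summand of $S$ if and only if $\alpha=(1,\ldots,1,a)$ for some $a$. In that case $\Hom^\oplus_{kG}(Y_\alpha,S)$ is Cohen--Macaulay of dimension $a$, and its Hilbert series is given by an explicit product.
\end{theorem}

Section~\ref{s:not} fixes notation. In Section~\ref{s:orbit} we construct the maps and prove that they are surjective. In Sections~\ref{s:borel} and \ref{s:frob} we prove that they are injective, first for the Borel subgroup and then in general. Sections~\ref{s:sum}--\ref{s:ng} contain the applications and an extension to arbitrary base rings, and Section~\ref{s:ex} has some examples.

\section{Notation}
\label{s:not}

Throughout, $k=\F_q$ has characteristic $p$ and $n,m\geq 1$. Linear maps, subspaces and tensor products are over $k$, and algebras are commutative. Let $E$ be the span of $x_1,\ldots,x_n$ in $S$, so that $G=\Gl(E)$. For a subgroup $H\leq G$ and a $kH$-module $M$, let $I_HM$ be the span of the elements $(\sigma-1)v$ with $\sigma\in H$ and $v\in M$. Thus $M_H=M/I_HM$.

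Fix a composition $\alpha=(\alpha_1,\ldots,\alpha_\ell)$ of $n$ and put $n_i=\alpha_1+\cdots+\alpha_i$. If $n_{i-1}<j\leq n_i$ we say that $x_j$ is in block $i$ and write $[j]=i$. Let $E_i$ be the span of $x_1,\ldots,x_{n_i}$, with $E_0=0$, and let $P=P_\alpha$ be the stabiliser of the flag $E_1\subset\cdots\subset E_\ell$. The composition $(n)$ gives $G$, and $(1,\ldots,1)$ gives the Borel subgroup $B$. The index of $B$ in $P$ is prime to $p$.

A \emph{type} is a sequence of integers $\beta=(\beta_1,\ldots,\beta_\ell)$ with $0\leq\beta_i\leq\alpha_i$. We put $b_i=\beta_1+\cdots+\beta_i$, $b_0=0$ and $b=|\beta|=b_\ell$. Given $\beta$, take the first $\beta_i$ variables from block $i$, for each $i$, and list them in order as $z_1,\ldots,z_b$.

A \emph{point} with values in a $k$-algebra $K$ is a linear map $\xi:E\to K$. It extends to a homomorphism $S\to K$, written $g\mapsto g(\xi)$, and $G$ acts on points by composition. The \emph{flag} of $\xi$ is the chain $\xi(E_1)\subseteq\cdots\subseteq\xi(E_\ell)$. Its successive increases in dimension form a type.

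\begin{lemma}
\label{l:orbits}
The $P$-orbits of points with values in $K$ correspond bijectively, via their flags, to the chains of $\ell$ subspaces of $K$ whose successive increases in dimension form a type.
\end{lemma}

\begin{proof}
The flag is constant on orbits. Given a chain of type $\beta$, choose $v_1,\ldots,v_b$ such that the first $b_i$ of them form a basis of its $i$th term. The point $\xi_0$ that sends $z_u$ to $v_u$ and the other variables to $0$ has this flag. Let $\xi$ be another such point. For each $i$, lift the $v_u$ with $b_{i-1}<u\leq b_i$ to $E_i$, and adjoin a basis of a complement of $E_{i-1}\cap\ker\xi$ in $E_i\cap\ker\xi$. We obtain a basis of $E$ adapted to the $E_i$, hence an element $\sigma\in P$ with $\xi\sigma=\xi_0$.
\end{proof}

For $H\leq G$, let $N_H$ denote the number of $H$-orbits of points with values in $\F_{q^m}$.

A \emph{$q$-polynomial} is a polynomial in $y$ that involves only the powers $y^{q^j}$. The remainder of one $q$-polynomial on division by a monic one is again a $q$-polynomial. If $f$ is monic of degree $N$, we write $\res_f(h)$ for the coefficient of $y^{N-1}$ in the remainder of $h$ modulo $f$.

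For a finite subspace $W$ of a domain over $k$, put $f_W(y)=\prod_{w\in W}(y-w)$. This is a $q$-polynomial \cite[8.1]{Benson}, so its derivative is the constant $c_W=\prod_{0\neq w\in W}w$. The Lagrange interpolation formula therefore reads
\begin{equation}
\label{e:lag}
c_W\,h(y)=\sum_{w\in W}h(w)\frac{f_W(y)}{y-w}\qquad\text{if }\deg h<|W|.
\end{equation}
Apply this to the remainder of an arbitrary polynomial $h$ and compare the coefficients of $y^{|W|-1}$. We find that
\begin{equation}
\label{e:sum}
\sum_{w\in W}h(w)=c_W\res_{f_W}(h).
\end{equation}
In particular, $\sum_{w\in W}w^v=0$ for $0\leq v\leq|W|-2$, where $0^0=1$.

Given a type $\beta$, take new variables $w_1,\ldots,w_b$ and let $W_i$ be the span of the first $b_i$ of them. Let $P_\beta\leq\Gl(W_\ell)$ be the stabiliser of all the $W_i$ and put
\[
D_\beta=k[w_1,\ldots,w_b]^{P_\beta}.
\]
By the theorem of Dickson and its parabolic version \cite{KM, Hewett}, $D_\beta$ is a polynomial ring on generators of degrees $q^{b_i}-q^j$, for $1\leq i\leq\ell$ and $b_{i-1}\leq j<b_i$. The product of these degrees is $|P_\beta|$. The polynomials $f_i=f_{W_i}$ lie in $D_\beta[y]$ and each of them divides $f_\ell$.

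Let $J_\beta\leq D_\beta$ be the ideal generated by the coefficients of the remainder of $y^{q^m}$ modulo $f_\ell$, and put $R_\beta=D_\beta/J_\beta$.

\begin{lemma}
\label{l:R}
If $b>m$ then $R_\beta=0$. If $b\leq m$ then $J_\beta$ is generated by a regular sequence of $b$ homogeneous elements and
\[
\Hs(R_\beta,t)=\frac{\prod_{j=0}^{b-1}(1-t^{q^m-q^j})}{\prod_{i=1}^{\ell}\prod_{j=b_{i-1}}^{b_i-1}(1-t^{q^{b_i}-q^j})}.
\]
Furthermore, $\sum_\beta\dim_kR_\beta=N_P$.
\end{lemma}

\begin{proof}
If $b>m$ then the remainder is $y^{q^m}$ itself. Otherwise it has the form $\sum_{j<b}\lambda_jy^{q^j}$, with $\lambda_j$ homogeneous of degree $q^m-q^j$. Suppose that the $w_u$ are given values in a field at which all the $\lambda_j$ vanish. Then $f_\ell$ divides $y^{q^m}$, so all its roots are $0$, and hence so are the $w_u$. Thus the $\lambda_j$ form a system of parameters in the polynomial ring $D_\beta$, and the formula follows.

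Setting $t=1$ gives $\dim_kR_\beta=|P_\beta|^{-1}\prod_{j<b}(q^m-q^j)$, which is the number of chains of type $\beta$ in $\F_{q^m}$. Now use Lemma~\ref{l:orbits}.
\end{proof}

Invariants and cofixed spaces of $Q$ are dual to each other, as was observed in \cite{LRS}. Let $\res:Q\to k$ take the coefficient of $\prod_jx_j^{q^m-1}$.

\begin{lemma}
\label{l:dual}
For any $H\leq G$, the form $(u,g)\mapsto\res(ug)$ induces a perfect pairing between $Q^H$ and $Q_H$. In particular, $\Hs(Q^H,t)=t^{n(q^m-1)}\Hs(Q_H,t^{-1})$.
\end{lemma}

\begin{proof}
The form is perfect on $Q$, as one sees on monomials, so we only need it to be invariant. The top degree part of $Q$ is a line. Diagonal matrices act trivially on it because $q-1$ divides $q^m-1$, and transvections do so because they have order $p$. These elements generate $G$.
\end{proof}

\section{Orbit Sums}
\label{s:orbit}

For each type $\beta$, define a linear map $\rho_\beta:S\to D_\beta$ by
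\[
\rho_\beta(x_1^{a_1}\cdots x_n^{a_n})=\prod_{j=1}^n\res_{f_{[j]}}(y^{a_j}).
\]
It lowers degrees by
\[
d_\beta=\sum_{i=1}^\ell\alpha_i(q^{b_i}-1).
\]
Let $X_\beta$ be the finite set of points $\xi:E\to W_\ell$ such that $\xi(E_i)\subseteq W_i$ for all $i$, and put $\kappa_\beta=\prod_ic_{W_i}^{\alpha_i}$. This is a non-zero element of $D_\beta$.

\begin{lemma}
\label{l:rho}
We have:
\begin{enumerate}
\item $\kappa_\beta\,\rho_\beta(g)=\sum_{\xi\in X_\beta}g(\xi)$ for all $g\in S$.
\item $\rho_\beta(I_PS)=0$.
\item $\rho_\beta$ maps the ideal $(x_1^{q^m},\ldots,x_n^{q^m})$ into $J_\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point of $X_\beta$ is an independent choice of $\xi(x_j)\in W_{[j]}$ for each $j$. Thus, for a monomial $g$, part (1) is a product of instances of \eqref{e:sum}. Part (2) follows because $P$ permutes $X_\beta$.

For part (3) we may assume that $b\leq m$. The congruence $y^{q^m}\equiv\sum_j\lambda_jy^{q^j}$ holds modulo $f_\ell$, hence modulo each $f_i$. Therefore
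\[
\res_{f_i}(y^{a+q^m})=\sum_j\lambda_j\res_{f_i}(y^{a+q^j})\in J_\beta
\]
for every $a\geq 0$.
\end{proof}

Next we construct a right inverse to the sum of the $\rho_\beta$. Let
\[
\Delta(z)=\det\bigl(z_u^{q^{v-1}}\bigr)_{1\leq u,v\leq b}
\]
be the Moore determinant, with value $1$ when $b=0$. It vanishes at any point $\xi$ for which $\xi(z_1),\ldots,\xi(z_b)$ are linearly dependent. Put
\[
\mu_\beta=\prod_{j=1}^nx_j^{q^{b_{[j]}}-1},\qquad
g_\beta=\Delta(z)\cdot\frac{\mu_\beta}{z_1z_2^q\cdots z_b^{q^{b-1}}}.
\]
If $z_u$ is in block $i$ then $u\leq b_i$, so $q^{u-1}\leq q^{b_i}-1$. Thus the fraction is a monomial and $g_\beta$ is a homogeneous polynomial of degree $d_\beta$. For $h\in D_\beta$, write $h(z)\in S$ for the result of substituting $z_u$ for $w_u$.

\begin{proposition}
\label{p:section}
For all types $\beta,\gamma$ and all $h\in D_\beta$,
\[
\rho_\gamma\bigl(h(z)g_\beta\bigr)=\begin{cases}h&\text{if }\gamma=\beta,\\0&\text{otherwise.}\end{cases}
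\]
\end{proposition}

\begin{proof}
Write $b'_i$ and $W'_i$ for the partial sums and the subspaces attached to $\gamma$, and suppose that the sum of $h(z)g_\beta$ over $X_\gamma$ is not zero. This sum is a product. One factor is a sum over the values of $z_1,\ldots,z_b$. Each remaining variable, in block $i$ say, contributes the factor
\[
\sum_{w\in W'_i}w^{q^{b_i}-1}.
\]

Because of $\Delta(z)$, the first factor can be non-zero only if the $z_u$ can be given independent values. This forces $b'_i\geq b_i$ for all $i$. We show that $b'_i\leq b_i$ by induction on $i$. If $\beta_i<\alpha_i$ then the displayed factor occurs, and by \eqref{e:sum} it vanishes when $b'_i>b_i$. If $\beta_i=\alpha_i$ then $b'_i\leq b'_{i-1}+\alpha_i=b_{i-1}+\beta_i=b_i$. Hence $\gamma=\beta$.

Now consider the sum over $X_\beta$. Only the points at which the $\xi(z_u)$ are independent contribute. For such a point, $w_u\mapsto\xi(z_u)$ defines an element of $P_\beta$, so $h(z)$ takes the value $h$. Thus $\rho_\beta(h(z)g_\beta)=h\,\rho_\beta(g_\beta)$.

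Any monomial of degree $d_\beta$ other than $\mu_\beta$ has some exponent smaller than the corresponding exponent of $\mu_\beta$, so it is killed by $\rho_\beta$. Also $\rho_\beta(\mu_\beta)=1$. Therefore $\rho_\beta(g_\beta)$ is the coefficient of $\mu_\beta$ in $g_\beta$. This is the coefficient of $z_1z_2^q\cdots z_b^{q^{b-1}}$ in $\Delta(z)$, which is $1$.
\end{proof}

\begin{corollary}
\label{c:surj}
The $\rho_\beta$ induce surjections $S_P\to\bigoplus_\beta D_\beta$ and $Q_P\to\bigoplus_\beta R_\beta$.
\end{corollary}

\section{The Borel Subgroup}
\label{s:borel}

The bound obtained in this section is a consequence of the main theorem of \cite{HHN1}, where a basis of $Q^B$ is constructed. We give a short independent proof by working in the cofixed space.

For a monomial $x^a=x_1^{a_1}\cdots x_n^{a_n}$, define integers $r_0,\ldots,r_n$ by $r_0=0$ and
\[
r_j=\begin{cases}r_{j-1}&\text{if }a_j<q^{r_{j-1}},\\ r_{j-1}+1&\text{otherwise.}\end{cases}
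\]
Call $x^a$ \emph{admissible} if, for every $j$, the exponent $a_j$ is divisible by $q-1$ and $a_j+1$ is divisible by $q^{r_{j-1}}$. These conditions say that
\begin{equation}
\label{e:adm}
a_j+1=c\,q^{r_{j-1}}\quad\text{for some $c\geq 1$ with }c\equiv 1\pmod{q-1}.
\end{equation}
We then have $r_j=r_{j-1}$ if $c=1$. In all other cases $c\geq q$ and $r_j=r_{j-1}+1$.

\begin{proposition}
\label{p:span}
The admissible monomials span $S_B$.
\end{proposition}

\begin{proof}
Use the lexicographic order with $x_n>\cdots>x_1$. It suffices to show that every monomial $x^a$ that is not admissible is the leading monomial of an element of $I_BS$.

If some $a_j$ is not divisible by $q-1$ then a diagonal matrix multiplies $x^a$ by a scalar different from $1$, and $x^a$ itself lies in $I_BS$. Otherwise, let $j$ be the least index at which \eqref{e:adm} fails and put $r=r_{j-1}$. Then
\[
a_j=sq^r+v\quad\text{with }s\geq 0\text{ and }0\leq v\leq q^r-2.
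\]
Let $j_1<\cdots<j_r$ be the indices before $j$ at which the sequence $r_0,r_1,\ldots$ increases. Condition \eqref{e:adm} holds at $j_u$ with $c\geq q$, so
\[
a_{j_u}\geq q^u-1\geq q^{u-1}(q-1).
\]

Let $W$ be the span of $x_{j_1},\ldots,x_{j_r}$. Exactly $q^{u-1}(q-1)$ elements of $W$ have $x_{j_u}$ as their largest variable. Hence the leading monomial of $c_W$ is $\prod_ux_{j_u}^{q^{u-1}(q-1)}$, which divides $x^a$. The leading monomial of $f_W(x_j)$ is $x_j^{q^r}$. Thus there is a monomial $\nu$, not involving $x_j$, such that
\[
g=\nu\,c_W\,x_j^v\,f_W(x_j)^s
\]
has leading monomial $x^a$.

For $w\in W$, let $\tau_w\in B$ send $x_j$ to $x_j-w$ and fix the other variables. It fixes $W$ pointwise, and it fixes $\nu$ and $f_W(x_j)$. Put $\phi=f_W(x_j)/x_j\in S$, so that $\tau_w\phi=f_W(x_j)/(x_j-w)$. By \eqref{e:lag} and the fact that $\sum_ww^v=0$,
\[
c_W\,x_j^v=\sum_{w\in W}w^v\,\tau_w\phi=\sum_{w\in W}w^v(\tau_w-1)\phi.
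\]
Therefore
\[
g=\sum_{w\in W}(\tau_w-1)\bigl(\nu\,w^vf_W(x_j)^s\phi\bigr)\in I_BS. \qedhere
\]
\end{proof}

\begin{corollary}
\label{c:borel}
We have $\dim_kQ_B\leq N_B$.
\end{corollary}

\begin{proof}
The space $Q_B$ is spanned by the admissible monomials with all exponents less than $q^m$. Choose the exponents in order. If $r_{j-1}=r$ then we need $1\leq c\leq q^{m-r}$ in \eqref{e:adm}. There is one choice with $r_j=r$ and there are $(q^{m-r}-1)/(q-1)$ choices with $r_j=r+1$.

By Lemma~\ref{l:orbits}, $N_B$ is the number of chains of $n$ subspaces of $\F_{q^m}$, starting from $0$, in which the dimension increases by at most $1$ at each step. A term of dimension $r$ has one successor of dimension $r$ and $(q^{m-r}-1)/(q-1)$ successors of dimension $r+1$. The two counts agree.
\end{proof}

\section{Frobenius Powers}
\label{s:frob}

We write $M(-d)$ for the graded module $M$ with its degrees raised by $d$.

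\begin{theorem}
\label{t:main}
For every parabolic subgroup $P=P_\alpha$, the maps $\rho_\beta$ induce isomorphisms of graded vector spaces
\[
Q_P\cong\bigoplus_\beta R_\beta(-d_\beta)\qquad\text{and}\qquad S_P\cong\bigoplus_\beta D_\beta(-d_\beta).
\]
The inverse maps are given on the summand indexed by $\beta$ by $h\mapsto h(z)g_\beta$.
\end{theorem}

The remaining step is to pass from $B$ to $P$. We use the comparison of $Q$ with a permutation module that was introduced in \cite{LRS}. The point is that the property of being liftable to this module is preserved by the transfer.

\begin{lemma}
\label{l:count}
We have $\dim_kQ^P=N_P$.
\end{lemma}

\begin{proof}
Let $F=S/(x_1^{q^m}-x_1,\ldots,x_n^{q^m}-x_n)$. The ideal contains $x^{q^m}-x$ for all $x\in E$, so $G$ acts on $F$. The algebra $\F_{q^m}\otimes F$ is the algebra of functions on the set of points with values in $\F_{q^m}$. Hence $\dim_kF^H=N_H$ for every $H\leq G$.

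Filter $F$ by degree. The natural $G$-equivariant surjection $Q\to\gr F$ is an isomorphism, since both sides have dimension $q^{mn}$. It identifies $\gr(F^H)$ with a subspace of $Q^H$ of dimension $N_H$. By Lemma~\ref{l:dual} and Corollary~\ref{c:borel}, $\dim_kQ^B\leq N_B$, so $\gr(F^B)=Q^B$.

Now let $u\in Q^P$ be homogeneous of degree $d$. It is the class of some $\tilde u\in F^B$ of degree at most $d$. The element $|P:B|^{-1}\tr^P_B\tilde u$ lies in $F^P$, has degree at most $d$, and has class $|P:B|^{-1}\tr_B^Pu=u$. Thus $\gr(F^P)=Q^P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The map $Q_P\to\bigoplus_\beta R_\beta$ is surjective by Corollary~\ref{c:surj}. Both sides have dimension $N_P$, by Lemmas~\ref{l:R}, \ref{l:dual} and \ref{l:count}, so it is an isomorphism.

For $S_P$, fix a degree $d$ and choose $m$ so that $q^m-q^n>d$. Then $S_d=Q_d$, and every $J_\beta$ is zero in degrees at most $d$. Thus in degree $d$ the second map coincides with the first. The description of the inverses follows from Proposition~\ref{p:section}.
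\end{proof}

We obtain the formulas conjectured in \cite[\S1]{LRS}.

\begin{corollary}
\label{c:hilb}
For every parabolic subgroup $P=P_\alpha$,
\[
\Hs(Q^P,t)=\sum_{|\beta|\leq m}t^{e_\beta}\,\frac{\prod_{j=0}^{|\beta|-1}(1-t^{q^m-q^j})}{\prod_{i=1}^{\ell}\prod_{j=b_{i-1}}^{b_i-1}(1-t^{q^{b_i}-q^j})},
\]
where $e_\beta=\sum_i(\alpha_i-\beta_i)(q^m-q^{b_i})$, and
\[
\Hs(S_P,t)=\sum_\beta\frac{t^{d_\beta}}{\prod_{i=1}^{\ell}\prod_{j=b_{i-1}}^{b_i-1}(1-t^{q^{b_i}-q^j})}.
\]
\end{corollary}

\begin{proof}
The second formula is immediate. By Lemma~\ref{l:R}, for $|\beta|\leq m$ we have $\Hs(R_\beta,t^{-1})=t^{-s_\beta}\Hs(R_\beta,t)$, where $s_\beta=\sum_i\beta_i(q^m-q^{b_i})$. Since $n(q^m-1)-d_\beta-s_\beta=e_\beta$, the first formula follows from Lemma~\ref{l:dual}.
\end{proof}

The invariants themselves can now be written down. In $R_\beta[y]$, each $f_i$ divides $y^{q^m}$; let $h_i$ be the quotient and put
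\[
u_\beta=\prod_{j=1}^nh_{[j]}(x_j)\in R_\beta\otimes Q.
\]
Choose a basis $\{\varepsilon_s\}$ of $R_\beta$ and write $u_\beta=\sum_s\varepsilon_s\otimes u_{\beta,s}$.

\begin{proposition}
\label{p:basis}
The elements $u_{\beta,s}$, for $|\beta|\leq m$, form a basis of $Q^P$.
\end{proposition}

\begin{proof}
The remainder of $h_iy^a$ modulo $y^{q^m}=h_if_i$ is $h_i$ times the remainder of $y^a$ modulo $f_i$. Since $h_i$ is monic, $\res_{y^{q^m}}(h_iy^a)=\res_{f_i}(y^a)$ in $R_\beta$. Taking products, we find that $\sum_s\res(u_{\beta,s}\,g)\,\varepsilon_s$ is the image of $\rho_\beta(g)$ in $R_\beta$, for every $g\in S$. By Theorem~\ref{t:main}, the functionals $g\mapsto\res(u_{\beta,s}\,g)$ form a basis of the dual of $Q_P$. Now apply Lemma~\ref{l:dual}.
\end{proof}

\section{Summands}
\label{s:sum}

For an indecomposable $kG$-module $M$ of finite dimension, $\Hom^\oplus_{kG}(M,S)$ denotes the quotient of $\Hom_{kG}(M,S)$ by the maps that are not split injective. It is a graded $S^G$-module. If the endomorphism ring of $M$ has residue field $k$, then its dimension in degree $d$ is the multiplicity of $M$ as a summand of $S_d$ \cite[\S2]{Sy}.

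Let $U$ be the unipotent radical of $P=P_\alpha$, so that $N_G(U)=P$ and $L=P/U=\prod_i\Gl_{\alpha_i}(k)$. The Steinberg module $\St_\alpha$ of $L$ is the tensor product of the Steinberg modules of the factors. It is absolutely simple and projective, and it is a summand of the permutation module on the cosets of $B/U$. As a $kP$-module it has vertex $U$ and trivial source. Let $Y_\alpha$ be its Green correspondent for $G$. The $Y_\alpha$ are precisely the indecomposable summands of $k[G/B]$ \cite{Cabanes}.

Write $c_{n,i}$ for the coefficient of $y^{q^i}$ in $f_E(y)$, so that $S^G=k[c_{n,0},\ldots,c_{n,n-1}]$. If $\xi$ is a point with values in a domain and its image $W$ has dimension $b$, then
\begin{equation}
\label{e:dickson}
\sum_ic_{n,i}(\xi)\,y^{q^i}=f_W(y)^{q^{n-b}}.
\end{equation}

\begin{theorem}
\label{t:sum}
The module $\Hom^\oplus_{kG}(Y_\alpha,S)$ is zero unless $\alpha=(1,\ldots,1,a)$ for some $a\geq 1$. In that case it is free of rank $q^{a(a-1)/2}$ over $k[c_{n,n-a},\ldots,c_{n,n-1}]$, it is annihilated by the other $c_{n,i}$, and its Hilbert series is
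\[
\prod_{i=1}^{a}\frac{u^{q^{i-1}-1}}{1-u^{q^i-1}},\qquad\text{where }u=t^{q^{n-a}}.
\]
\end{theorem}

For comparison, the general bounds of \cite[6.1]{Sy} say here that the dimension is at most $\alpha_\ell$ and that a non-zero module has depth at least $1$. The case $a=n$ of the theorem is due to Kuhn and Mitchell \cite{KM}, and we use it in the proof.

\begin{proof}
By \cite[6.3]{Sy}, which is a functorial form of a theorem of Burry and Carlson, there is an isomorphism of $S^G$-modules
\[
\Hom^\oplus_{kG}(Y_\alpha,S)\cong\Hom^\oplus_{kP}(\St_\alpha,S).
\]
Put $a=\alpha_\ell$ and $\bar S=S/E_{\ell-1}S$, a polynomial ring in $a$ variables on which $U$ acts trivially. We claim that a $kP$-homomorphism $\varphi:\St_\alpha\to S$ is split injective if and only if the composite $\bar\varphi:\St_\alpha\to\bar S$ is not zero.

If $\bar\varphi\neq 0$ then it is injective, and it splits because $\St_\alpha$ is an injective $kL$-module. Hence $\varphi$ splits.

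Suppose that $\bar\varphi=0$ and let $g$ be in the image of $\varphi$. Then $g$ is $U$-invariant and lies in $E_{\ell-1}S$. A point fixed by $U$ kills $I_UE=E_{\ell-1}$, so $g$ vanishes there. Every other $U$-orbit of points has size divisible by $p$, and $g$ is constant on it. Thus the sum of $g$ over any finite $B$-stable set of points is zero. By Lemma~\ref{l:rho}(1) and Theorem~\ref{t:main}, both applied to $B$, the image of $g$ in $S_B$ is zero. So $\varphi$ induces the zero map $(\St_\alpha)_B\to S_B$. But $(\St_\alpha)_B\neq 0$ by Frobenius reciprocity, so $\varphi$ is not split injective. This proves the claim.

Let $T$ be the image of $S^U$ in $\bar S$. Since $\St_\alpha$ is projective over $kL$, the map $\Hom_{kL}(\St_\alpha,S^U)\to\Hom_{kL}(\St_\alpha,T)$ is surjective, and the claim gives
\[
\Hom^\oplus_{kG}(Y_\alpha,S)\cong\Hom_{kL}(\St_\alpha,T).
\]

The elements $f_{E_{[j]-1}}(x_j)$, for $1\leq j\leq n$, are $U$-invariant. They form a system of parameters and the product of their degrees is $|U|$, so they generate $S^U$ \cite[3.9.4]{DK}. Those with $[j]<\ell$ map to $0$ in $\bar S$, and the others map to $x_j^{q^{n-a}}$. Thus $T$ is the polynomial ring on these $a$ powers. The last factor $\Gl_a(k)$ of $L$ acts on the generators of $T$ in the natural way, and the other factors act trivially.

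It follows that $\Hom_{kL}(\St_\alpha,T)=0$ unless $\alpha_i=1$ for all $i<\ell$. In the remaining case, the Hilbert series is that of the Steinberg module of $\Gl_a(k)$ in a polynomial ring in $a$ variables of degree $q^{n-a}$. By \cite{KM} this is the stated product. By \eqref{e:dickson}, the elements $c_{n,n-a},\ldots,c_{n,n-1}$ map to the Dickson invariants of $T$ and the other $c_{n,i}$ map to $0$. Finally, $T$ is free over its Dickson algebra, and $\Hom_{kL}(\St_\alpha,T)$ is a summand of $T$ over this algebra because $\St_\alpha$ is a summand of $kL$. It is therefore free, and its rank can be read off from the Hilbert series.
\end{proof}

\section{Dickson Invariants}
\label{s:dickson}

The spaces $S_P$, $Q_P$ and $Q^P$ are modules over $S^P$. The direct sum decompositions of Theorem~\ref{t:main} need not respect this structure, but an associated filtration does.

Let $O_\beta\subseteq X_\beta$ be the $P$-orbit of points with flag $(W_i)$. An element of $S^P$ takes a single value on $O_\beta$, and this gives a homomorphism $\pi_\beta:S^P\to D_\beta$. Evaluation at a point of $O_\beta$ maps $S$ onto $k[w_1,\ldots,w_b]$, so $D_\beta$ is finite over the image of $\pi_\beta$. It is thus a Cohen--Macaulay $S^P$-module of dimension $|\beta|$.

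Write $\gamma\preceq\beta$ if every partial sum of $\gamma$ is at most the corresponding partial sum of $\beta$. Choose a total order on the types that refines $\preceq$.

\begin{theorem}
\label{t:filt}
For each type $\beta$, the subspace $K_\beta\leq S_P$ that corresponds to $\bigoplus_{\gamma\geq\beta}D_\gamma$ is an $S^P$-submodule. The factors of this filtration are the modules $D_\beta(-d_\beta)$, with $S^P$ acting through $\pi_\beta$. The induced filtration of $Q_P$ has factors $R_\beta(-d_\beta)$, and the dual filtration of $Q^P$ has factors $R_\beta(-e_\beta)$.
\end{theorem}

\begin{proof}
Put $\theta_\beta(g)=\sum_{\xi\in O_\beta}g(\xi)$, so that $\theta_\beta(cg)=\pi_\beta(c)\theta_\beta(g)$ for $c\in S^P$. By Lemma~\ref{l:orbits}, every orbit in $X_\beta$ other than $O_\beta$ has some type $\gamma\prec\beta$, and the sum of $g$ over it is obtained from $\theta_\gamma(g)$ by a substitution of the variables. Hence, by Lemma~\ref{l:rho}(1),
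\[
\kappa_\beta\,\rho_\beta(g)=\theta_\beta(g)\quad\text{whenever $\theta_\gamma(g)=0$ for all $\gamma\prec\beta$.}
\]
By induction on $\beta$, the $\rho_\gamma$ with $\gamma<\beta$ and the $\theta_\gamma$ with $\gamma<\beta$ have the same common kernel, which is $K_\beta$. Thus $K_\beta$ is a submodule, and $\rho_\beta$ is $S^P$-linear on it. This proves the statement for $S_P$.

By Theorem~\ref{t:main}, the image of $K_\beta$ in $Q_P$ corresponds to $\bigoplus_{\gamma\geq\beta}R_\gamma$, which proves the statement for $Q_P$. The pairing of Lemma~\ref{l:dual} is compatible with multiplication by $S^P$, and each non-zero $R_\beta$ is a complete intersection, so it is self-dual up to a shift. The shifts were calculated in Corollary~\ref{c:hilb}.
\end{proof}

A filtration of $Q^G$ by modules over the Dickson algebra, described in terms of a conjectural basis, was predicted in \cite{HHN2}.

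When $P=G$, a type is just an integer $b$ with $0\leq b\leq n$. By \eqref{e:dickson}, $\pi_b$ sends $c_{n,n-b},\ldots,c_{n,n-1}$ to the $q^{n-b}$th powers of the generators $c_{b,0},\ldots,c_{b,b-1}$ of $D_b$. Lifting a basis of each factor of the filtration gives an explicit structure theorem, in the sense of \cite{Sy4}.

\begin{corollary}
Let $Z_b\leq S_G$ be the span of the elements $g_b\prod_{i<b}c_{b,i}(z)^{s_i}$ with $0\leq s_i<q^{n-b}$. Then $\dim_kZ_b=q^{b(n-b)}$ and multiplication induces an isomorphism
\[
\bigoplus_{b=0}^nk[c_{n,n-b},\ldots,c_{n,n-1}]\otimes Z_b\longrightarrow S_G.
\]
\end{corollary}

\section{The Non-Graded Case}
\label{s:ng}

The polynomial $y^{q^m}$ can be replaced by any monic $q$-polynomial $f$ of degree $q^m$, with coefficients in any $k$-algebra $A$. Put
\[
Q_f=(A\otimes S)/(f(x_1),\ldots,f(x_n)).
\]
The group $G$ acts on $Q_f$, because $f$ is $k$-linear. Let $R_\beta(f)$ be the quotient of $A\otimes D_\beta$ by the coefficients of the remainder of $f$ modulo $f_\ell$.

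\begin{theorem}
The maps $\rho_\beta$ induce an isomorphism $(Q_f)_P\cong\bigoplus_\beta R_\beta(f)$. Both $(Q_f)_P$ and $(Q_f)^P$ are free $A$-modules of rank $N_P$, and their formation commutes with every base change $A\to A'$.
\end{theorem}

\begin{proof}
If $b>m$ then $R_\beta(f)=0$. Otherwise the remainder is $\sum_{j<b}\lambda'_jy^{q^j}$, where $\lambda'_j$ is $\lambda_j$ plus terms of lower degree. Now $D_\beta$ is free over $k[\lambda_0,\ldots,\lambda_{b-1}]$. Comparing terms of highest degree shows that the same homogeneous basis is a basis of $A\otimes D_\beta$ over $A[\lambda'_0,\ldots,\lambda'_{b-1}]$, and that the $\lambda'_j$ are algebraically independent over $A$. Thus $R_\beta(f)$ is free over $A$ of rank $\dim_kR_\beta$.

The proof of Lemma~\ref{l:rho}(3) shows that the map is well defined, and it is surjective by Proposition~\ref{p:section}. In $Q_f$, each $x_j^{q^m}$ is equal to a combination of terms of lower degree. By induction on degree, lifts of a homogeneous basis of $Q_P$ generate $(Q_f)_P$ over $A$. We have a surjection from a module with $N_P$ generators to a free module of rank $N_P$, and this must be an isomorphism.

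The monomials with exponents less than $q^m$ form an $A$-basis of $Q_f$. The coefficient of $\prod_jx_j^{q^m-1}$ in this basis is a $G$-invariant functional, by the argument of Lemma~\ref{l:dual}. It defines a perfect pairing on $Q_f$, because the matrix of $\res_f(y^iy^j)$, for $0\leq i,j<q^m$, is triangular about the antidiagonal, with entries $1$ there. Hence $(Q_f)^P\cong\Hom_A((Q_f)_P,A)$. Cofixed spaces always commute with base change, and so do duals of free modules of finite rank.
\end{proof}

\section{Examples}
\label{s:examples}\label{s:ex}

Let $P=G$, $m=2$ and $n\geq 2$. The types $b=0$ and $b=2$ have $R_b=k$ and contribute the invariants $(x_1\cdots x_n)^{q^2-1}$ and $1$. For $b=1$ we have $f_1=y^q-cy$ with $c=w_1^{q-1}$, and
\[
R_1=k[c]/(c^{q+1}),\qquad h_1=\sum_{i=0}^qc^iy^{(q-i)(q-1)}.
\]
By Proposition~\ref{p:basis}, a basis of $Q^G$ is completed by the $q+1$ elements
\[
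\sum_{i_1+\cdots+i_n=s}\ \prod_{j=1}^nx_j^{(q-i_j)(q-1)},\qquad 0\leq s\leq q.
\]
When $q=n=2$ these are $x_1^2x_2^2$, $x_1^2x_2+x_1x_2^2$ and $x_1^2+x_1x_2+x_2^2$.

Now let $G=\Gl_3(\F_2)$. The permutation module on the $21$ complete flags is the sum of $Y_{(1,1,1)}$, $Y_{(1,2)}$, $Y_{(2,1)}$ and $Y_{(3)}$, of dimensions $1$, $6$, $6$ and $8$. By Theorem~\ref{t:sum}, their multiplicities as summands of $S$ have generating functions
\[
\frac{1}{1-t^4},\qquad\frac{t^2}{(1-t^2)(1-t^6)},\qquad 0,\qquad\frac{t^4}{(1-t)(1-t^3)(1-t^7)}.
\]
In particular, $S_4\cong Y_{(1,1,1)}\oplus Y_{(1,2)}\oplus Y_{(3)}$, which accounts for all $15$ dimensions.

Theorem~\ref{t:main} implies that a polynomial lies in $I_PS$ as soon as its sum over every $P$-orbit of points is zero. This can fail for other subgroups, even for those that contain a Sylow $p$-subgroup of $G$. Take $H=\Sl_2(\F_4)$. In characteristic $2$ the coefficient of $x_1x_2$ in a quadratic form is $H$-invariant, so $x_1x_2\notin I_HS$. Consider the orbits of the subgroup of substitutions $x_2\mapsto x_2+\lambda x_1$, for points with values in a field. If $\xi(x_1)=0$ then $\xi$ is fixed and $x_1x_2$ vanishes there. Otherwise the sum of $x_1x_2$ over the orbit of $\xi$ is $\sum_{\lambda\in\F_4}\xi(x_1)(\xi(x_2)+\lambda\xi(x_1))=0$. Thus $x_1x_2$ has sum zero over every $H$-orbit.

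\begin{thebibliography}{99}

\bibitem{Benson} D.~J. Benson, \emph{Polynomial Invariants of Finite Groups}, London Math. Soc. Lecture Note Series 190, Cambridge University Press, 1993.

\bibitem{Cabanes} M. Cabanes, Brauer morphism between modular Hecke algebras, \emph{J. Algebra} 115 (1988).

\bibitem{DK} H. Derksen and G. Kemper, \emph{Computational Invariant Theory}, 2nd edition, Springer, 2015.

\bibitem{DS} C. Drescher and A.~V. Shepler, Invariants of polynomials mod Frobenius powers, \emph{J. Algebra} 556 (2020).

\bibitem{Goyal} P. Goyal, Invariant theory of finite general linear groups modulo Frobenius powers, \emph{Comm. Algebra} 46 (2018).

\bibitem{HHN1} L.~M. Ha, N.~D.~H. Hai and N.~V. Nghia, A proof of the Lewis--Reiner--Stanton conjecture for the Borel subgroup, preprint, 2024.

\bibitem{HHN2} L.~M. Ha, N.~D.~H. Hai and N.~V. Nghia, On modular invariants of the truncated polynomial rings in low ranks, preprint, 2024.

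\bibitem{Hewett} T.~J. Hewett, Modular invariant theory of parabolic subgroups of $GL_n(\F_q)$ and the associated Steenrod modules, \emph{Duke Math. J.} 82 (1996).

\bibitem{Hoang} L.~X. Hoang, On modular invariants of truncated polynomial rings, arXiv:2605.30397.

\bibitem{KS} D.~B. Karagueuzian and P. Symonds, The module structure of a group action on a polynomial ring: a finiteness theorem, \emph{J. Amer. Math. Soc.} 20 (2007), 931--967.

\bibitem{KM} N.~J. Kuhn and S.~A. Mitchell, The multiplicity of the Steinberg representation of $GL_n\F_q$ in the symmetric algebra, \emph{Proc. Amer. Math. Soc.} 96 (1986), 1--6.

\bibitem{LRS} J. Lewis, V. Reiner and D. Stanton, Invariants of $GL_n(\F_q)$ in polynomials modulo Frobenius powers, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 147 (2017), 831--873.

\bibitem{Phuc} D.~V. Phuc, On modular invariants of the truncated polynomial ring in rank four, preprint, 2025.

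\bibitem{Sy4} P. Symonds, Structure theorems over polynomial rings, \emph{Adv. Math.} 208 (2007), 408--421.

\bibitem{Sy} P. Symonds, The module structure of a group action on a ring, arXiv preprint, 2022; version of 26 March 2024.

\end{thebibliography}

\end{document}
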